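\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\op}{\boldsymbol\rho}
\newcommand{\opp}{\boldsymbol p}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title[The Coulomb gas uniformly in $\hbar$]{The Quantum Coulomb Gas near Equilibrium, Uniformly in the Planck Constant}
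\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quantum mean-field limit is known to be uniform in the Planck constant for regular potentials, and for the Coulomb potential when the limit is monokinetic. We study $N$ particles at positive temperature on the three-dimensional torus, with the exact Coulomb repulsion. We prove that, in the Gibbs state, the one-particle fluctuation fields evolve in mean square according to the linearized Hartree equation. The error is $O(N^{-1/9})$ uniformly in $\hbar\in(0,1]$, and it grows polynomially in time. With no relation between $N$ and $\hbar$, we deduce the random phase approximation for the response function, Landau damping for the many-body system, the linearized mean-field dynamics of all states of bounded relative entropy, and a central limit theorem for Maxwellian product data.
\end{abstract}

\maketitle
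\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The quantum optimal transport pseudometrics of Golse, Mouhot and Paul~\cite{GMP,GP17} were designed to pass from the $N$-body Schr\"odinger equation to the Hartree and Vlasov equations with no condition linking $N$ and $\hbar$. Lafleche~\cite{L} compared them with weak norms. He bounded the gap by the Wigner--Yanase skew information, and thereby enlarged the class of admissible initial data. These many-body estimates, like those of~\cite{GPP,GLW}, require a regular potential. The case of physical interest is the Coulomb potential in dimension three.

For this potential, a limit with $N$ and $\hbar$ unrelated was obtained by Golse and Paul~\cite{GP22} from Serfaty's inequality~\cite{S}. It requires a monokinetic limit, that is, a cold plasma. Results for fermions with singular potentials, such as~\cite{CLS}, tie $\hbar$ to $N$. When the velocities are spread, an estimate valid for every $\hbar$ must also cover classical hard collisions, which occur at distance $1/N$. The classical problem has advanced very recently. Duality methods treat less singular forces~\cite{BDJ,DJ,NN}, and He and Lin~\cite{HL,HL2} derived the Vlasov--Poisson equation without cutoff for short times. Duerinckx and Jabin~\cite{DJeq} treated classical fluctuations around equilibrium for singular potentials, and this is the work closest to ours. On the quantum side, Gaussian fluctuations are known for fixed $\hbar$~\cite{BKS}, and a dynamical random phase approximation is known for the Fermi ball with regular potentials~\cite{BNPSS}.

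We give what is, to our knowledge, the first derivation of mean-field dynamics for a warm three-dimensional Coulomb gas that holds for all values of $\hbar$. There is no cutoff and no noise, the temperature is arbitrary, and times may grow like a power of $N$. The result concerns the linear regime around thermal equilibrium, with Boltzmann statistics as in~\cite{GMP}. We do not solve the nonlinear problem for general data, which remains open uniformly in $\hbar$.

\subsection{Fluctuation fields and the linearized Hartree equation}

Let $\T=(\R/2\pi\Z)^3$, with Lebesgue measure normalized to mass one, and let
\[
V(x)=\sum_{k\in\Z^3\setminus\{0\}}\frac{e^{ik\cdot x}}{|k|^2}.
\]
If $d(x)$ denotes the distance from $x$ to $0$, then $V-2\pi^2/d$ is Lipschitz. Thus $V$ is bounded below, belongs to $L^2$ and has mean zero. For $N\ge2$, $\hbar\in(0,1]$ and $\opp=-i\hbar\nabla$, the Hamiltonian on $L^2(\T^N)$ is
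\[
H=\sum_{j=1}^N\frac{|\opp_j|^2}{2}+W,\qquad W=\frac1N\sum_{j<l}V(x_j-x_l).
\]
We fix $\beta>0$. Unless stated otherwise, constants depend only on $\beta$. We write $\tr$ and $\Tr$ for the one-particle and $N$-particle traces, and $\|\cdot\|_p$ for Schatten norms. States have trace one. The Gibbs state and the Maxwellian are
\[
G=\frac{e^{-\beta H}}{\Tr e^{-\beta H}},\qquad M=\frac{e^{-\beta|\opp|^2/2}}{\tr e^{-\beta|\opp|^2/2}}.
\]
We set $\langle A\rangle=\Tr(GA)$ and $A(t)=e^{itH/\hbar}Ae^{-itH/\hbar}$.

For $k\in\Z^3$ and $\eta\in\R^3$, the Weyl operator $w(k,\eta)=e^{i(k\cdot x+\eta\cdot\opp)}$ acts by
\[
w(k,\eta)\psi(x)=e^{ik\cdot(x+\hbar\eta/2)}\,\psi(x+\hbar\eta).
\]
The quantity $\tr(Mw(k,\eta))$ vanishes for $k\ne0$. For $k=0$ we call it $\widehat M(\eta)$, and it lies in $(0,1]$. The fluctuation fields are
\[
X(k,\eta)=\frac1{\sqrt N}\sum_{j=1}^N\big(w_j(k,\eta)-\tr(Mw(k,\eta))\big),\qquad X_k=X(k,0).
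\]
They are the Fourier coefficients of the fluctuation of the empirical Wigner function. The $X_k$ are those of the charge density.

The Hartree equation linearized at $M$ is
\begin{equation}\label{eq:hartree}
i\hbar\,\partial_tg=\big[\tfrac12|\opp|^2,g\big]+[V*\rho_g,M],\qquad \rho_g(x)=g(x,x).
\end{equation}
We understand it in its Duhamel form. For $\widehat g(t,k,\eta)=\tr(g(t)w(k,\eta))$, this reads
\begin{equation}\label{eq:volterra}
\widehat g(t,k,\eta)=\widehat g(0,k,\eta+tk)-\int_0^t\ell\big(k,\eta+(t-s)k\big)\,\widehat g(s,k,0)\dd s,
\end{equation}
where
\[
\ell(k,\eta)=\frac{2\sin(\hbar\,k\cdot\eta/2)}{\hbar|k|^2}\,\widehat M(\eta)\quad(k\neq0),\qquad \ell(0,\eta)=0 .
\]
Note that $|\ell(k,\eta)|\le|\eta|$. Let $L_k(t)=\ell(k,tk)$, and let $r_k$ solve $r_k+L_k*r_k=L_k$, the convolution being over $[0,t]$.

We define $Y(t,k,\eta)$ as the operator-valued solution of~\eqref{eq:volterra} with initial value $X(k,\eta)$. It is a sum of one-particle operators. For instance,
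\begin{equation}\label{eq:Y}
Y(t,k,0)=X(k,tk)-\int_0^tr_k(t-s)\,X(k,sk)\dd s .
\end{equation}
This describes free particles dressed by their screening clouds, as in Rostoker's superposition principle~\cite{R}.

\subsection{The mean-square bound}

We measure errors with the norm
\[
\|A\|_G^2=\tfrac12\langle A^*A+AA^*\rangle ,
\]
and we write $\Lambda=(1+|k|+|\eta|)(1+t)$.

\begin{thm}\label{thm:main}
There is a constant $C$, depending only on $\beta$, such that for all $N\ge2$, $\hbar\in(0,1]$, $t\ge0$, $k\in\Z^3$ and $\eta\in\R^3$,
\[
\big\|X(k,\eta)(t)-Y(t,k,\eta)\big\|_G\le C\,\Lambda^7\,N^{-1/9}.
\]
\end{thm}

\begin{remark}
The fields are normalized to have size one. The theorem therefore describes the dynamics with an accuracy finer than the thermal noise, for $t\ll N^{1/63}$. We do not expect the exponents to be optimal.
\end{remark}

The invariance of $G$ reduces the theorem to a static estimate. This use of an invariant measure goes back at least to~\cite{BLLS}, and appears for classical mean-field systems in~\cite{DS,DJeq}. The difficulty is that the Coulomb force is not square integrable, so that the remainder in the equation of motion cannot be expected to be small in $\|\cdot\|_G$ when $N\hbar\lesssim1$. We estimate its singular part in the noncommutative $L^p$ norms~\cite{K}
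\[
\|A\|_{G,p}=\big\|G^{\frac1{2p}}AG^{\frac1{2p}}\big\|_p ,
\]
with $p$ close to $1$. We then return to $\|\cdot\|_G$ through the identity
\begin{equation}\label{eq:skew}
\|A\|_G^2=\|A\|_{G,2}^2+\cI_A,\qquad \cI_A=\tfrac12\big\|[A,\sqrt G]\big\|_2^2 .
\end{equation}
Here $\cI_A$ is the skew information of $G$. The idea that this quantity is the price of noncommutativity, and is small for thermal states, is taken from~\cite{L}.

\subsection{Application: linear response and Landau damping}

By Kubo's formula, the response of the density to a weak external potential is described by
\[
\chi_{N,\hbar}(t,k)=\frac i\hbar\,\big\langle[X_k(t),X_k^*]\big\rangle .
\]
The random phase approximation of Bohm and Pines~\cite{BP} predicts that $\chi_{N,\hbar}\approx|k|^2r_k$. Indeed, the Laplace transform of $r_k$ is $1-1/\varepsilon$, where $\varepsilon(k,z)=1+\int_0^\infty e^{-zt}L_k(t)\dd t$ is the Lindhard dielectric function. The next estimate is uniform despite the factor $1/\hbar$ in the definition of $\chi_{N,\hbar}$.

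\begin{thm}\label{thm:rpa}
For all $N\ge2$, $\hbar\in(0,1]$, $t\ge0$ and $k\ne0$,
\[
\big|\chi_{N,\hbar}(t,k)-|k|^2r_k(t)\big|\le C\,(1+|k|)^6(1+t)^6\,N^{-1/9}.
\]
\end{thm}

For the Vlasov--Poisson equation linearized at the Maxwellian, $L_k$ is replaced by $L_k^0(t)=t\,e^{-|k|^2t^2/2\beta}$. Let $r_k^0$ solve $r_k^0+L^0_k*r_k^0=L_k^0$.

\begin{cor}\label{cor:landau}
For each $k\ne0$ there are $C,c>0$, depending only on $\beta$ and $k$, such that
\[
\big|\chi_{N,\hbar}(t,k)-|k|^2r^0_k(t)\big|\le C(1+t)^6\big(N^{-1/9}+\hbar^2\big),\qquad |r_k^0(t)|\le Ce^{-ct}.
\]
\end{cor}

Thus Landau damping occurs in the exact many-body response whenever $N\to\infty$ and $\hbar\to0$, at any relative speed. For damping in the Hartree equation itself, uniformly in $\hbar$, see~\cite{BGLN}.

\subsection{Application to the mean-field limit and its fluctuations}

The initial state need not be $G$. Let $S(\op|\sigma)=\Tr\op\,(\log\op-\log\sigma)$ be the relative entropy.

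\begin{thm}\label{thm:entropy}
Let $\op$ be any $N$-particle state with $S(\op|G)<\infty$. Let $\gamma(t)$ be the average of the one-particle marginals of $e^{-itH/\hbar}\op\, e^{itH/\hbar}$, and set $g_N(t)=\sqrt N(\gamma(t)-M)$. If $g$ solves~\eqref{eq:hartree} with $g(0)=g_N(0)$, then
\[
\big|\widehat g_N(t,k,\eta)-\widehat g(t,k,\eta)\big|\le C\,\Lambda^7\,\frac{1+S(\op|G)}{\sqrt{\log N}} .
\]
\end{thm}

No factorization or regularity is assumed. Tensorized data are included, because
\begin{equation}\label{eq:product}
S(\sigma^{\otimes N}|G)=NS(\sigma|M)+\frac{\beta(N-1)}2\sum_{k\ne0}\frac{|\tr(\sigma e^{ik\cdot x})|^2}{|k|^2}+\log\cZ ,
\end{equation}
where $\cZ=\Tr e^{-\beta H}/(\tr e^{-\beta|\opp|^2/2})^N$ satisfies $1\le\cZ\le C$ by Section~\ref{sec:partition}.

Our last result is a version, uniform in $\hbar$, of the central limit theorem of Braun and Hepp~\cite{BH} for Maxwellian data. For a real trigonometric polynomial $u=\sum_{k\ne0}u_ke^{ik\cdot x}$, let $X_u=\sum_ku_kX_k$, and define the self-adjoint one-particle operator
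\[
A_u(t)=\sum_{k\neq 0}u_k\Big(w(k,tk)-\int_0^tr_k(t-s)\,w(k,sk)\dd s\Big).
\]

\begin{thm}\label{thm:clt}
Let $u_1,\dots,u_n$ be as above, let $t_1,\dots,t_n\ge0$, and set $A_m=A_{u_m}(t_m)$ and
\[
Q=\frac12\sum_m\tr(MA_m^2)+\sum_{m<m'}\tr(MA_mA_{m'}).
\]
Then, with $C$ depending on $\beta$, the $u_m$ and the $t_m$, but not on $N$ or $\hbar$,
\[
\Big|\Tr\big(M^{\otimes N}e^{iX_{u_1}(t_1)}\cdots e^{iX_{u_n}(t_n)}\big)-e^{-Q}\Big|\le\frac C{\sqrt{\log N}} .
\]
\end{thm}

\section{Estimates for the thermal state}

The eigenvectors of $H$ lie in its domain $H^2(\T^N)$, which the Weyl operators preserve. We identify operators defined on this domain with their matrices $(A_{mn})$ in an eigenbasis, and integrals of operators are taken entry by entry. The eigenvalues of $H$ and $G$ are denoted $E_n$ and $G_n$. The norms $\|\cdot\|_G$, $\|\cdot\|_{G,p}$ and the seminorm $A\mapsto\sqrt{\cI_A}$ are invariant under $A\mapsto A(t)$.

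\subsection{The partition function}\label{sec:partition}

Let $h\in L^2(\T)$ have mean zero, let $x_1,\dots,x_n$ be independent and uniform with $n\le N$, and set $F=\frac1N\sum_{l\le n}h(\cdot-x_l)$. Hoeffding's inequality in Hilbert spaces~\cite{P} gives
\begin{equation}\label{eq:hoeffding}
\mathbb P\big(\|F\|_{L^2}>u\|h\|_{L^2}\big)\le2e^{-Nu^2/2},\qquad
\big(\E\|F\|_{L^2}^q\big)^{1/q}\le C_q\,N^{-1/2}\|h\|_{L^2}.
\end{equation}
The von Bahr--Esseen inequality~\cite{BE} states that $\E|\sum\xi_l|^r\le C\sum\E|\xi_l|^r$ for independent centered variables and $1\le r\le2$. It gives
\begin{equation}\label{eq:vbe}
\big(\E\|F\|_{L^{4/3}}^{4/3}\big)^{3/4}\le C\,N^{-1/4}\|h\|_{L^{4/3}} .
\end{equation}

Bounds like the following one are familiar for classical Coulomb gases; see~\cite{BG} in dimension two. We include a short proof.

\begin{lem}\label{lem:partition}
For $n\le N$ and $\lambda>0$, let $W_n=\frac1N\sum_{j<l\le n}V(x_j-x_l)$ and $Z_n=\int_{\T^n}e^{-\lambda W_n}$. Then $1\le Z_n\le C_\lambda$.
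\end{lem}

\begin{proof}
The lower bound is Jensen's inequality. For the upper bound we start with Onsager's argument. The function $V_s=e^{s\Delta}V$ is of positive type, and $V_s(0)\le Cs^{-1/2}$. Moreover $V\ge V_s-s$, by positivity of the heat kernel. Taking $s=N^{-2/3}$ yields
\[
W_n\ge-\tfrac12V_s(0)-\tfrac12Ns\ge-CN^{1/3}.
\]
Let $\E_n$ denote expectation for the density $e^{-\lambda W_n}/Z_n$, and let $\phi_n=\frac1N\sum_{l\le n}V(\cdot-x_l)$. This density is at most $e^{CN^{1/3}}$. By~\eqref{eq:hoeffding}, the probability that $\|\phi_n\|_{L^2}>u$ is thus at most $2e^{CN^{1/3}-cNu^2}$, and so
\begin{equation}\label{eq:cubic}
\E_n\|\phi_n\|_{L^2}^3\le C/N .
\end{equation}
Since $\phi_n\ge-C$, we have $|e^{-\lambda\phi_n}-1+\lambda\phi_n|\le C\phi_n^2$. Since $\phi_n$ has mean zero, it follows that
\begin{equation}\label{eq:ratio}
1\le\frac{Z_{n+1}}{Z_n}=\E_n\int_\T e^{-\lambda\phi_n}\le1+C\,\E_n\|\phi_n\|_{L^2}^2 .
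\end{equation}
In the same way, as $V$ is of positive type and square integrable,
\[
\int_\T(V*\phi_n)\,e^{-\lambda\phi_n}\le-\lambda\int_\T\phi_n\,V*\phi_n+C\|V*\phi_n\|_{L^\infty}\|\phi_n\|_{L^2}^2\le C\|\phi_n\|_{L^2}^3 .
\]
We expand the square and use the symmetry between particles to get
\[
\E_{n+1}\|\phi_{n+1}\|_{L^2}^2=\frac{n+1}{N^2}\|V\|_{L^2}^2+\frac{n+1}N\,\frac{Z_n}{Z_{n+1}}\,\E_n\int_\T(V*\phi_n)\,e^{-\lambda\phi_n}\le\frac CN ,
\]
by~\eqref{eq:cubic}. Hence~\eqref{eq:ratio} gives $Z_{n+1}\le(1+C/N)Z_n$, and $Z_1=1$.
\end{proof}

We transfer this bound to $G$ with the Feynman--Kac formula, in the form used by Ginibre~\cite{Gi}. For $a=\hbar\eta$, consider the unnormalized Brownian bridge measure for the generator $\hbar^2\Delta/2$, on paths $\omega:[0,\beta]\to\T$ from $x$ to $x+a$. Integrate it over the \emph{base point} $x$, divide by $\tr e^{-\beta|\opp|^2/2}$, and call the result $\mu_a$. This measure is translation invariant and has mass $\widehat M(\eta)\le1$. In particular, each $\omega(\tau)$ is uniformly distributed.

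From now on, $\E$ denotes expectation for independent loops of law $\mu_0$. For a family of $n\le N$ paths, let $\cW_n=\int_0^\beta W_n(\omega(\tau))\dd\tau$, and write $\cW=\cW_N$. Jensen's inequality in $\tau$ and Lemma~\ref{lem:partition} give
\begin{equation}\label{eq:loops}
1\le\E\,e^{-q\cW_n}\le C_q\qquad\text{for all }q>0 .
\end{equation}
The Feynman--Kac formula reads $\cZ=\E\,e^{-\cW}$ and $\langle f\rangle=\cZ^{-1}\E[f(\omega(0))e^{-\cW}]$. Since $V\ge-C$, deleting one path increases $\cW$ by at most a constant. We delete the first path and integrate over it. This shows that, for $h\ge0$,
\begin{equation}\label{eq:pair}
\langle h(x_1-x_2)\rangle\le C\|h\|_{L^1}.
\end{equation}

\subsection{Entropy and moments of the fields}

We use the entropy inequality~\cite{OP}, valid for states $\op,\sigma$ and for $A$ self-adjoint and bounded above:
\begin{equation}\label{eq:entropy}
\Tr(\op A)\le S(\op|\sigma)+\log\Tr(\sigma e^A).
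\end{equation}

\begin{lem}\label{lem:moments}
Let $X=X(k,\eta)$. For every state $\op$ and every $q\in(1,\infty)$,
\[
\Tr\big(\op\,(X^*X+XX^*)\big)\le C\big(1+S(\op|G)\big),\qquad \|X\|_{G,q}\le C_q .
\]
\end{lem}

\begin{proof}
Suppose that $S(\op|G)<\infty$. Then $\op$ has finite energy, because $e^{-\beta H/2}$ is trace class, and
\[
S(\op|G)=S(\op|M^{\otimes N})+\beta\Tr(\op W)+\log\cZ .
\]
By~\eqref{eq:entropy} and Lemma~\ref{lem:partition}, $-2\beta\Tr(\op W)\le S(\op|M^{\otimes N})+C$. Therefore
\[
S(\op|M^{\otimes N})\le2S(\op|G)+C.
\]
Let $A$ be the real or imaginary part of $X$. In the state $M^{\otimes N}$, it is distributed as a normalized sum of independent centered variables bounded by $2$. Hence $\Tr(M^{\otimes N}e^{cA^2})\le2$ for some $c>0$, and~\eqref{eq:entropy} proves the first bound.

For the second bound, let $p$ be the conjugate exponent of $q$. By duality, it suffices to bound $\Tr(G^{\frac1{2q}}AG^{\frac1{2q}}P)$ for nonzero $P\ge0$ with $\|P\|_p\le1$, supported in a finite-dimensional spectral subspace of $H$. Write $G^{\frac1{2q}}PG^{\frac1{2q}}=m\op$, where $\op$ is a state. H\"older's inequality gives $m\le1$. The relative entropy is at most the sandwiched R\'enyi divergence of order $p>1$~\cite{ML}, that is,
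\[
S(\op|G)\le q\log\big\|G^{-\frac1{2q}}\op\,G^{-\frac1{2q}}\big\|_p\le q\log(1/m).
\]
By the first bound, $m\,|\Tr(\op A)|\le Cm\sqrt{1+q\log(1/m)}\le C_q$.
\end{proof}

\subsection{The skew information}

For the operators considered below, set
\[
\cE(A)=\big\langle[A^*,[H,A]]\big\rangle=\sum_{m,n}(G_n-G_m)(E_m-E_n)|A_{mn}|^2 .
\]
The inequality $(\sqrt a-\sqrt b)^2\le\frac14(a-b)(\log a-\log b)$ shows that $\cI_A\le\frac\beta8\cE(A)$.

\begin{lem}\label{lem:skew}
We have $\cE(X_k)=\hbar^2|k|^2$ and $\cE(X(k,\eta))\le\hbar^2|k|^2+C\hbar|\eta|$.
\end{lem}

\begin{proof}
Let $w=w(k,\eta)$. Since $w^*\opp\,w=\opp+\hbar k$, the kinetic energy contributes exactly $\hbar^2|k|^2$. With $a=\hbar\eta$ and $b=V-V(\cdot+a)$, the potential contributes
\[
\frac1{N^2}\sum_{j\ne l}\big\langle[w_j^*+w_l^*,\,b(x_j-x_l)\,w_j]\big\rangle .
\]
Each summand consists of four terms $\pm\langle U\,b(x_j-x_l)\,U'\rangle$, where $U$ and $U'$ are products of Weyl operators. Conjugation by such a product only translates $|b|$. By the Cauchy--Schwarz inequality and~\eqref{eq:pair}, each term is at most $C\|b\|_{L^1}\le C|a|\,\|\nabla V\|_{L^1}$.
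\end{proof}

\section{Proof of the mean-square bound}

\subsection{Classical case}

We first explain the strategy informally when $\hbar=0$. The remainder in the linearized equation is then $N^{-3/2}$ times a sum over pairs of centered terms containing $\nabla V(x_j-x_l)$. For independent particles these terms are essentially orthogonal, so the mean square is of order $\|\nabla V\|_{L^2}^2/N$, which is infinite. The Gibbs weight removes the distances below $1/N$, but this only brings the mean square down to order one.

Now cut the force at a distance $\delta$. The far part has mean square $1/(N\delta)$, and the near part has mean absolute value $\sqrt N\delta$. Both are small for $\delta=N^{-3/4}$, and they remain so at all times by invariance of the measure. The time integral of the remainder is also a combination of fluctuation fields, so it is bounded in every $L^q$. By interpolation, it is small in $L^2$.

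In the quantum case the remainder contains translations, and the far part is no longer a function on a probability space. We recover the orthogonality by opening two Brownian loops.

\subsection{Quantum case}

Fix $k$ and $\eta$, and write $a=\hbar\eta$ and $w=w(k,\eta)$. For $B\in L^2(\T)$ with mean zero, define
\begin{gather*}
R[B]=\frac1{N^{3/2}}\sum_{j\ne l}\big(B(x_j-x_l)\,w_j-m_B\,e^{ik\cdot x_l}\big),\\
m_B=\widehat M(\eta)\,e^{ik\cdot a/2}\int_\T B(y)\,e^{ik\cdot y}\dd y .
\end{gather*}
Note that $|m_B|\le\|B\|_{L^1}$, and that $m_B=0$ if $k=0$.

\begin{prop}\label{prop:static}
Uniformly in $k$, $\eta$, $\hbar$ and $p\in[1,2]$,
\begin{align}
\|R[B]\|_G^2&\le C\big(N^{-1}\|B\|_{L^2}^2+N^{-1/4}\|B\|_{L^{4/3}}^2\big),\label{eq:far}\\
\|R[B]\|_{G,p}&\le C\,N^{1/2}\|B\|_{L^p}.\label{eq:near}
\end{align}
\end{prop}

\begin{proof}
We begin with~\eqref{eq:near}. For a multiplication operator $h\ge0$, the Araki--Lieb--Thirring inequality~\cite{A} gives
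\[
\big\|h^{1/2}G^{\frac1{2p}}\big\|_{2p}^{2p}=\Tr\big(G^{\frac1{2p}}hG^{\frac1{2p}}\big)^p\le\langle h^p\rangle .
\]
We apply this to $h=|B|(x_j-x_l)$ and to its translate $w_j^*hw_j$. H\"older's inequality and~\eqref{eq:pair} then give $\|B(x_j-x_l)w_j\|_{G,p}\le C\|B\|_{L^p}$. Also $\|e^{ik\cdot x_l}\|_{G,p}\le1$. Summing over the pairs proves~\eqref{eq:near}.

We turn to~\eqref{eq:far}. The adjoint of $R[B]$ is the operator of the same form associated with $(-k,-\eta)$ and $\overline B(\cdot-a)$. It is therefore enough to bound $\|R[B]\sqrt G\|_2^2$. Let $T_j$ be the translation of $x_j$ by $a$, and set
\[
B_1=e^{ik\cdot a/2}B,\qquad B_0(y)=-m_B\,e^{-ik\cdot y}.
\]
Both functions have mean zero and satisfy $\|B_\sigma\|_{L^r}\le\|B\|_{L^r}$ for $r\ge1$. The choice of $m_B$ means that
\begin{equation}\label{eq:cancel}
\int_\T\big(B_0(y)+\widehat M(\eta)B_1(y)\big)\,e^{ik\cdot y}\dd y=0 .
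\end{equation}
We have $R[B]=N^{-1/2}\sum_jR_j$, where
\[
R_j=f_{j,0}+f_{j,1}T_j,\qquad f_{j,\sigma}(x)=\frac{e^{ik\cdot x_j}}N\sum_{l\ne j}B_\sigma(x_j-x_l).
\]
By symmetry,
\begin{equation}\label{eq:two}
\|R[B]\sqrt G\|_2^2=\|R_1\sqrt G\|_2^2+(N-1)\Tr(R_1GR_2^*).
\end{equation}

\emph{The diagonal term.} The quantity $\|f_{1,\sigma}T_1^\sigma\sqrt G\|_2^2$ is the expectation in $G$ of $|f_{1,\sigma}|^2$, with $x_1$ translated by $-\sigma a$. As in the proof of~\eqref{eq:pair}, we delete the first loop from $\cW$ and integrate over it. By H\"older's inequality, \eqref{eq:hoeffding} and~\eqref{eq:loops},
\[
\|f_{1,\sigma}T_1^\sigma\sqrt G\|_2^2\le C\,\E\Big[e^{-\cW_{N-1}}\Big\|\frac1N\sum_{l\ge2}B_\sigma(\cdot-x_l)\Big\|_{L^2}^2\Big]\le\frac CN\|B\|_{L^2}^2 .
\]
Here $\cW_{N-1}$ refers to the loops $\omega_2,\dots,\omega_N$, and $x_l$ is the base point of $\omega_l$.

\emph{The off-diagonal term.} In terms of the integral kernel of $G$,
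\[
\Tr(R_1GR_2^*)=\sum_{\sigma,\sigma'\in\{0,1\}}\int_{\T^N}f_{1,\sigma}(x)\,\overline{f_{2,\sigma'}(x)}\;G(x+\sigma ae_1,\,x+\sigma'ae_2)\dd x ,
\]
where $ae_j$ shifts the $j$-th particle by $a$. Let $\check\mu_a$ be the image of $\mu_a$ under time reversal, the base point being now the final point. The Feynman--Kac formula turns the last expression into
\begin{equation}\label{eq:open}
\frac1\cZ\,\E\sum_{\sigma,\sigma'}\iint f_{1,\sigma}(x)\,\overline{f_{2,\sigma'}(x)}\;e^{-\cW}\,\mu_{\sigma a}(\mathrm d\omega_1)\,\check\mu_{\sigma'a}(\mathrm d\omega_2).
\end{equation}
The expectation is over the loops $\omega_3,\dots,\omega_N$, and $x$ lists all the base points. We freeze these $N-2$ loops and set
\[
F_\sigma=\frac1N\sum_{l\ge3}B_\sigma(\cdot-x_l),\qquad \Phi_\tau=\frac1N\sum_{l\ge3}V(\cdot-\omega_l(\tau)).
\]
Then $\cW=\cW_{N-2}+\phi(\omega_1)+\phi(\omega_2)+\theta$, where
\[
\phi(\omega)=\int_0^\beta\Phi_\tau(\omega(\tau))\dd\tau,\qquad \theta=\frac1N\int_0^\beta V(\omega_1(\tau)-\omega_2(\tau))\dd\tau .
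\]
Both $\phi$ and $\theta$ are bounded below by a constant. Moreover
\[
f_{1,\sigma}=e^{ik\cdot x_1}\big(F_\sigma(x_1)+N^{-1}B_\sigma(x_1-x_2)\big),
\]
and similarly for $f_{2,\sigma'}$. Write $\|F\|_{L^r}=\|F_0\|_{L^r}+\|F_1\|_{L^r}$. We factor out $e^{-\cW_{N-2}}$ and split the sum of double integrals in~\eqref{eq:open} into three parts.

The first part collects the terms containing $B_\sigma(x_1-x_2)$ or $\overline{B_{\sigma'}(x_2-x_1)}$. The base points $x_1$ and $x_2$ are independent and uniform, so this part is at most
\[
J_1=C\big(N^{-1}\|B\|_{L^1}\|F\|_{L^1}+N^{-2}\|B\|_{L^2}^2\big).
\]

In the remaining terms we write $e^{-\theta}=1+(e^{-\theta}-1)$, where $|e^{-\theta}-1|\le C|\theta|$. When one of the two paths is fixed, the position of the other at time $\tau$ is uniform. The Cauchy--Schwarz inequality thus gives
\begin{multline*}
\iint|F_\sigma(x_1)|\,|F_{\sigma'}(x_2)|\,|V(\omega_1(\tau)-\omega_2(\tau))|\dd\mu_{\sigma a}\dd\check\mu_{\sigma'a}\\
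\le\|V\|_{L^1}\|F_\sigma\|_{L^2}\|F_{\sigma'}\|_{L^2}.
\end{multline*}
Hence the part containing $e^{-\theta}-1$ is at most $J_2=CN^{-1}\|F\|_{L^2}^2$.

The third part factorizes as $\Theta\,\overline{\Theta'}$, where
\[
\Theta=\sum_\sigma\int e^{ik\cdot x_1}F_\sigma(x_1)\,e^{-\phi(\omega_1)}\,\mu_{\sigma a}(\mathrm d\omega_1),
\]
and $\Theta'$ is the same expression with $\check\mu_{\sigma a}$. The measures $\mu_0$ and $\mu_a$ have masses $1$ and $\widehat M(\eta)$. By~\eqref{eq:cancel}, both $\Theta$ and $\Theta'$ would vanish if $e^{-\phi}$ were replaced by $1$. Since $|e^{-\phi}-1|\le C|\phi|$, the Cauchy--Schwarz inequality gives
\[
|\Theta\,\overline{\Theta'}|\le J_3=C\,\|F\|_{L^2}^2\Big(\int_0^\beta\|\Phi_\tau\|_{L^2}\dd\tau\Big)^2 .
\]

It remains to average over the frozen loops. By H\"older's inequality, \eqref{eq:hoeffding}, \eqref{eq:vbe} and~\eqref{eq:loops},
\begin{align*}
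|\Tr(R_1GR_2^*)|&\le\E\big[e^{-\cW_{N-2}}(J_1+J_2+J_3)\big]\\
&\le C\big(N^{-5/4}\|B\|_{L^{4/3}}^2+N^{-2}\|B\|_{L^2}^2\big).
\end{align*}
Inserting the two bounds in~\eqref{eq:two} proves~\eqref{eq:far}.
\end{proof}

We also need the stability of the Maxwellian, in a form that is uniform in $\hbar$.

\begin{lem}\label{lem:resolvent}
For all $k$ and all $t\ge0$, we have $|r_k(t)|\le t$.
\end{lem}

\begin{proof}
We may assume $k\ne0$. Let $M_n$ be the eigenvalue of $M$ on $e^{in\cdot x}$, and let $\zeta_n=\hbar\,k\cdot(n+k/2)$. Expanding $\widehat M(tk)$ gives
\[
L_k(t)=\frac1{\hbar|k|^2}\sum_n(M_n-M_{n+k})\sin(\zeta_nt)=\int\frac{\sin(\zeta t)}\zeta\,\nu(\mathrm d\zeta).
\]
The measure $\nu$ is positive, because $M_{n+k}=e^{-\beta\hbar\zeta_n}M_n$. Its mass is $L_k'(0)=1$. On $L^2(\nu)$, let $e$ be the constant function $1$, and let $\Omega^2=\zeta^2+|e\rangle\langle e|\ge0$. The vector $y(t)=\Omega^{-1}\sin(\Omega t)\,e$ solves
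\[
y''+\zeta^2y=-\langle e,y\rangle\,e,\qquad y(0)=0,\quad y'(0)=e .
\]
By Duhamel's formula, $\langle e,y\rangle=L_k-L_k*\langle e,y\rangle$. Thus $r_k=\langle e,y\rangle$, and $\|y(t)\|\le t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B^\eta=\frac i\hbar\big(V-V(\cdot+\hbar\eta)\big)$. A direct computation gives $m_{B^\eta}=-\ell(k,\eta)$ and
\begin{align*}
\frac i\hbar[W,X(k,\eta)]&=\frac1{N^{3/2}}\sum_{j\ne l}B^\eta(x_j-x_l)\,w_j\\
&=R[B^\eta]-\Big(1-\frac1N\Big)\ell(k,\eta)X_k .
\end{align*}
The free evolution over a time $t$ sends $X(k,\eta)$ to $X(k,\eta+tk)$. Set $\eta_s=\eta+(t-s)k$, so that $|\eta_s|\le\Lambda$. By Duhamel's formula, the defect
\begin{equation}\label{eq:D1}
D=D(t,k,\eta):=X(k,\eta)(t)-X(k,\eta+tk)+\int_0^t\ell(k,\eta_s)X_k(s)\dd s
\end{equation}
is also given by
\begin{equation}\label{eq:D2}
D=\int_0^t\Big(R[B^{\eta_s}]+\frac{\ell(k,\eta_s)}NX_k\Big)(s)\dd s ,
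\end{equation}
where $R$ is taken with the parameters $(k,\eta_s)$. The second term in the integrand has operator norm at most $\Lambda N^{-1/2}$. We claim that
\begin{equation}\label{eq:claim}
\|D\|_G\le C\Lambda^3N^{-1/9}.
\end{equation}

Since $V-2\pi^2/d$ is Lipschitz, we have
\[
|B^\eta(x)|\le C|\eta|\,\big(d(x)^{-2}+d(x+\hbar\eta)^{-2}\big).
\]
Hence, for $|\eta|\le\Lambda$,
\begin{equation}\label{eq:weak}
\big|\{|B^\eta|>\Lambda u\}\big|\le Cu^{-3/2}\quad\text{for }u>0,\qquad \|B^\eta\|_{L^{4/3}}\le C\Lambda .
\end{equation}

Suppose first that $\hbar\ge N^{-1/4}$. Then $\|B^\eta\|_{L^2}\le CN^{1/4}$. By~\eqref{eq:far} and~\eqref{eq:D2}, $\|D\|_G\le C\Lambda^2N^{-1/8}$, which implies~\eqref{eq:claim}.

Suppose now that $\hbar<N^{-1/4}$. For $B=B^{\eta_s}$, let $B^\flat$ be the function $B\,\ind_{|B|>\Lambda N^{3/2}}$ minus its mean, and let $B^\sharp=B-B^\flat$. Take $p=81/80$, whose conjugate exponent is $q=81$. By~\eqref{eq:weak},
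\[
\|B^\sharp\|_{L^2}^2\le C\Lambda^2N^{3/4},\qquad\|B^\sharp\|_{L^{4/3}}\le C\Lambda,\qquad\|B^\flat\|_{L^p}\le C\Lambda N^{-13/18}.
\]
We split~\eqref{eq:D2} accordingly as $D=D^\sharp+D^\flat$, putting the term in $X_k$ into $D^\sharp$. Proposition~\ref{prop:static} and the invariance of the norms give
\[
\|D^\sharp\|_{G,2}\le\|D^\sharp\|_G\le C\Lambda^2N^{-1/8},\qquad\|D^\flat\|_{G,p}\le C\Lambda^2N^{-2/9}.
\]
On the other hand, \eqref{eq:D1} expresses $D$ as a combination of evolved fields, with total weight at most $3\Lambda^2$. Lemmas~\ref{lem:moments} and~\ref{lem:skew} therefore give
\[
\|D\|_{G,q}\le C\Lambda^2,\qquad \cI_D\le C\Lambda^6\hbar\le C\Lambda^6N^{-1/4}.
\]
By H\"older's inequality for Schatten norms,
\begin{align*}
\|D\|_{G,2}^2&=\Tr\big(\sqrt G\,D^*\sqrt G\,(D^\sharp+D^\flat)\big)\\
&\le\|D\|_{G,2}\|D^\sharp\|_{G,2}+\|D\|_{G,q}\|D^\flat\|_{G,p}.
\end{align*}
Thus $\|D\|_{G,2}^2\le C\Lambda^4N^{-2/9}$, and~\eqref{eq:claim} follows from~\eqref{eq:skew}.

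Finally, let $\Delta(t,k,\eta)=X(k,\eta)(t)-Y(t,k,\eta)$. By~\eqref{eq:D1} and the definition of $Y$,
\[
\Delta(t,k,\eta)=D(t,k,\eta)-\int_0^t\ell(k,\eta_s)\,\Delta(s,k,0)\dd s .
\]
For $\eta=0$ this is a closed equation, whose solution is $\Delta=D-r_k*D$. Lemma~\ref{lem:resolvent} and~\eqref{eq:claim} give
\begin{equation}\label{eq:density}
\|\Delta(t,k,0)\|_G\le C\,(1+|k|)^5(1+t)^5N^{-1/9}.
\end{equation}
Inserting this in the previous identity proves the theorem.
\end{proof}

\section{Proofs of the applications}

\subsection{Linear response}

\begin{proof}[Proof of Theorem~\ref{thm:rpa}]
For bounded $A$, we have
\[
\langle[A,X_k^*]\rangle=\sum_{m,n}(G_m-G_n)A_{mn}\overline{(X_k)_{mn}} .
\]
We use the Cauchy--Schwarz inequality and bound the logarithmic mean of $G_m$ and $G_n$ by their arithmetic mean. This gives Bogoliubov's inequality
\[
|\langle[A,X_k^*]\rangle|^2\le\beta\,\|A\|_G^2\,\cE(X_k)=\beta\hbar^2|k|^2\|A\|_G^2 .
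\]
By~\eqref{eq:density}, we may thus replace $X_k(t)$ by $Y(t,k,0)$ in $\chi_{N,\hbar}$, within the announced error. Next, the Weyl relations give
\[
\frac i\hbar[X(k,sk),X_k^*]=\frac{2\sin(\hbar|k|^2s/2)}\hbar\Big(\widehat M(sk)+\frac{X(0,sk)}{\sqrt N}\Big).
\]
By Lemma~\ref{lem:moments}, the expectation of this operator is $|k|^2L_k(s)+O(|k|^2sN^{-1/2})$. We conclude from~\eqref{eq:Y}, Lemma~\ref{lem:resolvent} and the identity $L_k-r_k*L_k=r_k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:landau}]
The exponential decay of $r_k^0$ is linear Landau damping for the Maxwellian with a repulsive interaction, which satisfies Penrose's condition; see~\cite[Sections~2 and~3]{MV}. The Poisson summation formula gives
\[
\big|\widehat M(\eta)-e^{-|\eta|^2/2\beta}\big|\le C\hbar^2(1+|\eta|^2).
\]
Indeed, the difference is $O(e^{-c/\hbar^2})$ for $|\eta|\le\pi/\hbar$, and the bound is trivial otherwise. Hence $|L_k-L_k^0|\le C\hbar^2(1+t)^3$. The resolvent identity reads
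\[
r_k-r_k^0=(\delta_0-r_k)*(\delta_0-r_k^0)*(L_k-L_k^0).
\]
By Lemma~\ref{lem:resolvent}, it gives $|r_k-r^0_k|\le C\hbar^2(1+t)^5$. It remains to apply Theorem~\ref{thm:rpa}.
\end{proof}

\subsection{States of bounded relative entropy}

\begin{lem}\label{lem:transfer}
Let $\op$ be a state, and let $S=S(\op|G)$. Let $A$ be bounded and self-adjoint, with $\|A\|_G\le\kappa N^{-1/9}$ and $\Tr(\op A^2)\le\kappa^2(1+S)$. Then
\[
\Tr(\op\,|A|)\le C\kappa\,\frac{1+S}{\sqrt{\log N}} .
\]
\end{lem}

\begin{proof}
The projection $P=\ind_{|A|>\kappa N^{-1/18}}$ satisfies $\langle P\rangle\le N^{-1/9}$. Applying~\eqref{eq:entropy} to $\frac19(\log N)P$ gives $\Tr(\op P)\le9(1+S)/\log N$. We conclude with
\[
\Tr(\op\,|A|)\le\kappa N^{-1/18}+\sqrt{\Tr(\op P)\,\Tr(\op A^2)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
By linearity of~\eqref{eq:volterra}, $\widehat g_N-\widehat g=\Tr(\op\,\Delta(t,k,\eta))$. By Lemma~\ref{lem:resolvent}, $\Delta$ is a combination of fields, evolved or not, with total weight at most $C\Lambda^4$. The relative entropy with respect to $G$ is conserved by the dynamics. Hence, by Lemma~\ref{lem:moments}, the real and imaginary parts $A$ of $\Delta$ satisfy
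\[
\Tr(\op A^2)\le C\Lambda^8\big(1+S(\op|G)\big).
\]
By Theorem~\ref{thm:main}, Lemma~\ref{lem:transfer} applies to them with $\kappa=C\Lambda^7$.
\end{proof}

\subsection{The central limit theorem}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Constants may now depend on the $u_m$ and $t_m$. Let $\op=M^{\otimes N}$, $\mathsf X_m=X_{u_m}(t_m)$ and $\mathsf Y_m=N^{-1/2}\sum_j(A_m)_j$. The operators $A_m$ are uniformly bounded, and $\tr(MA_m)=0$. A Taylor expansion gives
\[
\Tr\Big(\op\prod_me^{i\mathsf Y_m}\Big)=\Big(\tr M\prod_me^{iA_m/\sqrt N}\Big)^N=e^{-Q}+O(N^{-1/2}).
\]
We replace the $\mathsf Y_m$ by the $\mathsf X_m$ one at a time. With $\Delta_m=\mathsf X_m-\mathsf Y_m$, the $m$-th replacement costs $i\int_0^1\Tr(\op\,U\Delta_mU')\dd s$, where
\[
U=e^{i\mathsf X_1}\cdots e^{i\mathsf X_{m-1}}e^{is\mathsf X_m},\qquad U'=e^{i(1-s)\mathsf Y_m}e^{i\mathsf Y_{m+1}}\cdots e^{i\mathsf Y_n}.
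\]
By the Cauchy--Schwarz inequality,
\[
|\Tr(\op\,U\Delta_mU')|^2\le\Tr\big(U^*\op\,U\,|\Delta_m|\big)\,\Tr\big(U'\op\,U'^*|\Delta_m|\big).
\]
As in the previous proof, Lemma~\ref{lem:transfer} applies to $\Delta_m$. It is therefore enough to show that $U^*\op\,U$ and $U'\op\,U'^*$ have bounded relative entropy with respect to $G$.

The state $\op$ has bounded relative entropy by~\eqref{eq:product}, and the dynamics conserves this quantity. For the first state, it remains to control conjugation by $e^{\pm iX_u}$. We have
\[
e^{iX_u}He^{-iX_u}+e^{-iX_u}He^{iX_u}=2H+\frac{\hbar^2}N\sum_j|\nabla u(x_j)|^2 .
\]
If a state has relative entropy $S$, the relative entropies of its two conjugates thus add up to at most $2S+\beta\|\nabla u\|_{L^\infty}^2$. Both are nonnegative, so both are bounded.

The second state is $(vMv^*)^{\otimes N}$, where $v$ is a product of at most $n$ unitaries $e^{isA_m/\sqrt N}$ with $0\le s\le1$. Expanding the exponentials gives $v=1+\sum_{j\ge1}N^{-j/2}v_j$. Here $v_j$ is a superposition of operators $w(k,\eta)$ with $|k|\le Cj$, of total weight at most $C^j/j!$. Since $\tr(Mw(k,\eta))=0$ for $k\ne0$,
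\[
\sum_{k\ne0}\big|\tr(Mv^*e^{ik\cdot x}v)\big|^2\le\sum_{k\ne0}\Big(\sum_{j\ge|k|/C}\frac{(2C)^j}{j!\,N^{j/2}}\Big)^2\le\frac {C'}N .
\]
Moreover $[|\opp|^2,w(k,\eta)]=w(k,\eta)(2\hbar k\cdot\opp+\hbar^2|k|^2)$ and $\tr(M|\opp|^2)\le C$. Using also $\tr(M[|\opp|^2,v])=0$, we get
\begin{align*}
S(vMv^*|M)&=\frac\beta2\tr\big(M(v-1)^*[|\opp|^2,v]\big)\\
&\le\frac\beta2\,\|v-1\|_\infty\,\big\|[|\opp|^2,v]\sqrt M\big\|_2\le\frac CN .
\end{align*}
Formula~\eqref{eq:product} now bounds the relative entropy of the second state.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{A} H.~Araki. On an inequality of Lieb and Thirring. \emph{Lett. Math. Phys.} 19 (1990).

\bibitem{BE} B.~von Bahr and C.-G.~Esseen. Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. \emph{Ann. Math. Statist.} 36 (1965).

\bibitem{BLLS} H.~van Beijeren, O.~E.~Lanford, J.~L.~Lebowitz and H.~Spohn. Equilibrium time correlation functions in the low-density limit. \emph{J. Stat. Phys.} 22 (1980).

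\bibitem{BKS} G.~Ben Arous, K.~Kirkpatrick and B.~Schlein. A central limit theorem in many-body quantum dynamics. \emph{Comm. Math. Phys.} 321 (2013).

\bibitem{BNPSS} N.~Benedikter, P.~T.~Nam, M.~Porta, B.~Schlein and R.~Seiringer. Bosonization of fermionic many-body dynamics. \emph{Ann. Henri Poincar\'e} 23 (2022).

\bibitem{BGLN} D.~Bian, E.~Grenier, L.~Lafleche and Q.~H.~Nguyen. Quantum Landau damping with Coulomb repulsion in the whole space. arXiv:2609.02040.

\bibitem{BG} T.~Bodineau and A.~Guionnet. About the stationary states of vortex systems. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 35 (1999).

\bibitem{BP} D.~Bohm and D.~Pines. A collective description of electron interactions III. \emph{Phys. Rev.} 92 (1953).

\bibitem{BH} W.~Braun and K.~Hepp. The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles. \emph{Comm. Math. Phys.} 56 (1977).

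\bibitem{BDJ} D.~Bresch, M.~Duerinckx and P.-E.~Jabin. A duality method for mean-field limits with singular interactions. arXiv:2402.04695.

\bibitem{CLS} J.~J.~Chong, L.~Lafleche and C.~Saffirio. From many-body quantum dynamics to the Hartree--Fock and Vlasov equations with singular potentials. arXiv:2103.10946.

\bibitem{DJ} M.~Duerinckx and P.-E.~Jabin. A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations. arXiv:2608.04104.

\bibitem{DJeq} M.~Duerinckx and P.-E.~Jabin. Preprint on singular mean-field limits for fluctuations around equilibrium; cited here as described in~\cite{HL2}, where it is reference~7.

\bibitem{DS} M.~Duerinckx and L.~Saint-Raymond. Lenard--Balescu correction to mean-field theory. \emph{Probab. Math. Phys.} 2 (2021).

\bibitem{Gi} J.~Ginibre. Some applications of functional integration in statistical mechanics. In \emph{Statistical Mechanics and Quantum Field Theory} (Les Houches 1970). Gordon and Breach, 1971.

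\bibitem{GMP} F.~Golse, C.~Mouhot and T.~Paul. On the mean field and classical limits of quantum mechanics. \emph{Comm. Math. Phys.} 343 (2016).

\bibitem{GP17} F.~Golse and T.~Paul. The Schr\"odinger equation in the mean-field and semiclassical regime. \emph{Arch. Ration. Mech. Anal.} 223 (2017).

\bibitem{GP22} F.~Golse and T.~Paul. Mean-field and classical limit for the $N$-body quantum dynamics with Coulomb interaction. \emph{Comm. Pure Appl. Math.} 75 (2022).

\bibitem{GPP} F.~Golse, T.~Paul and M.~Pulvirenti. On the derivation of the Hartree equation in the mean field limit: uniformity in the Planck constant. arXiv:1606.06436.

\bibitem{GLW} G.~Guo, H.~Liang and Z.~Wang. Quantum relative entropy and the mean-field limit. arXiv:2605.08652.

\bibitem{HL} Z.~He and Z.~Lin. The mean-field limit for the three-dimensional Coulomb system with independent initial data. arXiv:2612.42283.

\bibitem{HL2} Z.~He and Z.~Lin. The Newtonian mean-field limit with independent initial data. arXiv:2612.43694.

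\bibitem{K} H.~Kosaki. Applications of the complex interpolation method to a von Neumann algebra: non-commutative $L^p$-spaces. \emph{J. Funct. Anal.} 56 (1984).

\bibitem{L} L.~Lafleche. Quantum optimal transport and weak topologies. arXiv preprint, June 2023.

\bibitem{MV} C.~Mouhot and C.~Villani. On Landau damping. \emph{Acta Math.} 207 (2011).

\bibitem{ML} M.~M\"uller-Lennert, F.~Dupuis, O.~Szehr, S.~Fehr and M.~Tomamichel. On quantum R\'enyi entropies: a new generalization and some properties. \emph{J. Math. Phys.} 54 (2013).

\bibitem{NN} P.~T.~Nam and T.~T.~Nguyen. Propagation of chaos with singular potentials: a weighted duality approach. arXiv:2611.25687.

\bibitem{OP} M.~Ohya and D.~Petz. \emph{Quantum Entropy and Its Use}. Springer, 1993.

\bibitem{P} I.~Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. \emph{Ann. Probab.} 22 (1994).

\bibitem{R} N.~Rostoker. Superposition of dressed test particles. \emph{Phys. Fluids} 7 (1964).

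\bibitem{S} S.~Serfaty. Mean field limit for Coulomb-type flows, with an appendix by M.~Duerinckx and S.~Serfaty. \emph{Duke Math. J.} 169 (2020).

\end{thebibliography}

\end{document}
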